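\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ch}{{\sf Ch}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\lin}{{\rm lin}}
\newcommand{\sph}{{\rm sph}}
\newcommand{\gen}{{\rm gen}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\CD}{CD}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Dimension-free growth of eigenvalues]{Sharp dimension-free growth of linear and nonlinear eigenvalues in $\CD(0,\infty)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

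\begin{abstract}
We prove that on every closed Riemannian manifold with nonnegative Ricci curvature, and on every bounded convex domain with Neumann conditions, the eigenvalues $0=\lambda_1<\lambda_2\leq\dots$ of the Laplacian satisfy $\lambda_k\leq C(k/l)^2\lambda_l$ for all $k\geq l\geq 2$, where $C$ is an absolute constant. The exponent is optimal. In particular, the ratio of two consecutive positive eigenvalues is bounded independently of the dimension and of the index. The result is a special case of an estimate for the min-max values of the $p$-Cheeger energy in proper $\CD(0,\infty)$ spaces, where the Laplacian may be nonlinear and geodesics may branch.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $n$, and write $\Ch(u)=\int_M|\nabla u|^2$ for its Dirichlet energy. We list the eigenvalues of $-\Delta$ with multiplicity as $0=\lambda_1<\lambda_2\leq\lambda_3\leq\dots$, so that
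\begin{equation}\label{eq:CF}
\lambda_k=\inf_{\dim L=k}\ \sup_{u\in L,\ \|u\|_2=1}\Ch(u).
\end{equation}
Colin de Verdi\`ere showed that, for $n\geq 3$, any finite part of the spectrum can be prescribed \cite{CdV}. In its simplest form, the question studied in this note is how far apart two eigenvalues can be when the Ricci curvature is nonnegative.

If constants are allowed to depend on $n$, the answer follows from classical comparison geometry \cite{Cheng,Buser}. The number of eigenvalues below $\lambda$ is comparable to the number of balls of radius $\lambda^{-1/2}$ needed to cover $M$, and this gives
\begin{equation}\label{eq:ratio}
\lambda_k\leq C\Bigl(\frac kl\Bigr)^2\lambda_l\qquad\forall k\geq l\geq 2
\end{equation}
with $C=C(n)$. The circle shows that the exponent cannot be lowered. The argument relies on volume doubling, which degenerates as $n\to\infty$.

Funano and Shioya \cite{FS}, building on work of E.~Milman \cite{Milman}, discovered that $\lambda_k/\lambda_2$ is nevertheless bounded in terms of $k$ alone. Liu \cite{Liu} then obtained the bound of optimal order $\lambda_k\leq Ck^2\lambda_2$, which is the case $l=2$ of \eqref{eq:ratio} with an absolute constant. His proof combines the improved Cheeger inequality of Kwok, Lau, Lee, Oveis Gharan and Trevisan \cite{KLLOT} with Ledoux's dimension-free form of Buser's inequality \cite{Ledoux}. These works led to the question whether
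\begin{equation}\label{eq:consecutive}
\lambda_{k+1}\leq C\lambda_k\qquad\forall k\geq 2
\end{equation}
holds with an absolute constant, see \cite{FS,Liu,Funano}. Liu's theorem gives \eqref{eq:consecutive} with a constant of order $k^2$. For the Neumann eigenvalues of convex domains in $\R^n$, Funano \cite{Funano} proved it with a constant of order $n^4$.

The natural framework for dimension-free statements is the condition $\CD(K,\infty)$ of Lott and Villani \cite{LV} and Sturm \cite{Sturm}. The class $\CD(0,\infty)$ contains the examples above, as well as all log-concave probability measures on finite-dimensional normed spaces. The Dirichlet energy is replaced by the Cheeger energy, which is a quadratic form only in the subclass $\RCD(0,\infty)$ of \cite{AGS14}. Ambrosio, Honda and Portegies \cite{AHP} developed a spectral theory without this restriction. They replaced the subspaces in \eqref{eq:CF} by sets of Krasnoselskii genus at least $k$. Under compactness assumptions, they proved that the resulting numbers are eigenvalues of the nonlinear Laplacian and that they depend continuously on the space. Related results for the $p$-Cheeger energies $\Ch_p$ can be found in \cite{NRV,Shimoyama}.

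The bounds on the growth of the spectrum in \cite{AHP} come from a compactness argument and depend on the dimension. The dimension also enters the estimates for Finsler manifolds in \cite{KSYZ} and, of course, the Weyl law for the $p$-Laplacian \cite{Mazurowski}.

We work with three min-max sequences for $\Ch_p$,
\[
\lambda_k^\gen\leq\lambda_k^\sph\leq\lambda_k^\lin .
\]
They are defined respectively by the genus, by odd images of spheres as in Dr\'abek and Robinson \cite{DR}, and by linear subspaces. When the energy is quadratic, all three agree with \eqref{eq:CF}. Our two main results hold in every proper $\CD(0,\infty)$ space, with constants depending only on $p\in(1,\infty)$.
\begin{itemize}
\item We show in Theorem~\ref{tmain} that both $\lambda_k^\sph$ and $\lambda_k^\lin$ satisfy
\[
\lambda_k\leq C\Bigl(\frac kl\Bigr)^p\lambda_l\qquad\forall k\geq l\geq 2.
\]
In particular, \eqref{eq:ratio} and \eqref{eq:consecutive} hold with an absolute constant for manifolds with nonnegative Ricci curvature, convex domains and log-concave measures. For the Krasnoselskii spectrum we obtain $\lambda_k^\gen\leq Ck^p\lambda_2^\gen$.
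\item We show in Theorem~\ref{tcopies} that, above the spectral gap, the set of all functions with Rayleigh quotient at most $\lambda$ has $j$ linear copies with disjoint supports among the functions with Rayleigh quotient at most $Cj^p\lambda$. The first result is a consequence of this one.
\end{itemize}

Multiplying low eigenfunctions by functions of a coordinate is an idea that goes back to Payne, P\'olya and Weinberger \cite{PPW}. The difficulty here is that there are no coordinates. We need a single function $g$ which oscillates at a prescribed scale wherever a function of low energy can live, including regions of arbitrarily small measure, and we cannot assemble it from a cover by balls. We find $g$ by maximizing oscillation minus energy. If $g$ were almost flat on a region with small boundary, we could improve it by inserting oscillations there.

Curvature is used only to show that such oscillations exist. This is the content of Proposition~\ref{pshort}: if two sets of comparable measure are far apart, a fixed fraction of one of them can be moved off itself by a prescribed short distance, with bounded compression. Its proof combines Rajala's interpolations with bounded density \cite{Rajala} with a region growing argument of the kind used in graph partitioning \cite{LR}. The passage from a very small target to a large source is in the spirit of Borell's lemma \cite{Borell}.

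We end with two questions that we do not settle. First, for nonquadratic energies we do not obtain the estimate with $l>2$ for $\lambda_k^\gen$. Theorem~\ref{tcopies} would give it if the genus were superadditive under joins, but this property is not available in general. Second, it would be interesting to know whether $\lambda_k\leq C(k/l)^2(\lambda_l+|K|)$ holds for the Laplacian in $\CD(K,\infty)$ spaces with $K<0$.

\section{Notation and preliminary results}

In this paper $(X,d)$ is a proper metric space, meaning that closed balls are compact, and $\meas$ is a Borel probability measure with full support. We fix $p\in(1,\infty)$ and write $\|\cdot\|$ for the norm of $L^p(\meas)$. The letters $c$ and $C$ denote positive constants which depend only on $p$ and may change from line to line. The total mass of a measure $\pi$ is denoted by $|\pi|$. The distance $d(A,B)$ between two sets is the infimum of the distances between their points, and it is $+\infty$ if one of them is empty.

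\smallskip\noindent
{\bf Cheeger energies.} The functional $\Ch_p:L^p(\meas)\to[0,\infty]$ is the $L^p$-lower semicontinuous envelope of $u\mapsto\int|\nabla u|^pd\meas$, defined on bounded Lipschitz functions, where $|\nabla u|$ is the local Lipschitz constant. Its finiteness domain $W^{1,p}$ is a vector lattice. By \cite{AGS13} one has $\Ch_p(u)=\int|Du|^pd\meas$, where $|Du|$ is the minimal $p$-weak upper gradient. We always fix Borel representatives, and we use the following standard rules.
\begin{itemize}
\item[(1)] (locality) $|Du|=|Dv|$ $\meas$-a.e.\ on $\{u=v\}$. Moreover $|Du|\leq\Lip(u)$ if $u$ is bounded and Lipschitz.
\item[(2)] (chain rule) $|D\phi(u)|\leq\Lip(\phi)|Du|$ for Lipschitz $\phi:\R\to\R$. If $u_1,\dots,u_n\in W^{1,p}$ are bounded and $F\in C^1(\R^n)$, then
\[
|DF(u_1,\dots,u_n)|\leq\sum_i|\partial_iF(u_1,\dots,u_n)|\,|Du_i|.
\]
\end{itemize}

\smallskip\noindent
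{\bf Geodesic plans.} Geodesics are minimizing and parametrized with constant speed on $[0,1]$, and $e_t(\gamma)=\gamma_t$. A \emph{geodesic plan} is a finite Borel measure $\Pi$ on the space of geodesics. If $(e_t)_\#\Pi\leq a\meas$ for all $t\in[0,1]$ and $\Pi$-a.e.\ geodesic has length at most $R$, the weak upper gradient property gives
\begin{equation}\label{eq:testplan}
\int|u(\gamma_1)-u(\gamma_0)|\,d\Pi(\gamma)\leq aR\int|Du|\,d\meas\qquad\forall u\in W^{1,p}.
\end{equation}
We call $\Pi$ \emph{optimal} if $(e_0,e_1)_\#\Pi$ minimizes $\int d^2$ among the couplings of its marginals. We need three facts from \cite[Chs.~4, 5 and 7]{Villani}. Every geodesic for the Wasserstein distance $W_2$ has the form $t\mapsto(e_t)_\#\Pi$ with $\Pi$ optimal. Restrictions of optimal plans are optimal. Finally, if $\Pi$ is optimal and its marginals have bounded support, there is a continuous function $\varphi:X\to\R$, a Kantorovich potential, such that for $\Pi$-a.e.\ $\gamma$
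\begin{equation}\label{eq:potential}
\varphi(x)-\varphi(\gamma_0)\leq d^2(x,\gamma_1)-d^2(\gamma_0,\gamma_1)\qquad\forall x\in X.
\end{equation}

\smallskip\noindent
{\bf $\CD(0,\infty)$ spaces.} For a probability measure $\nu$, set $\Ent(\nu)=\int\rho\log\rho\,d\meas$ if $\nu=\rho\meas$, and $\Ent(\nu)=+\infty$ if $\nu$ is not absolutely continuous. The space is $\CD(0,\infty)$ if any two probability measures $\nu_0,\nu_1$ with finite second moment and finite entropy are joined by a $W_2$-geodesic $\nu_t$ with
\[
\Ent(\nu_t)\leq(1-t)\Ent(\nu_0)+t\Ent(\nu_1)\qquad\forall t\in[0,1].
\]
A proper $\CD(0,\infty)$ space is geodesic. The condition enters our arguments only through the next lemma. It is due to Rajala \cite{Rajala} with $\max\{a,b\}$ in place of $a^{1-t}b^t$. Since the geometric mean is essential for us, we repeat his argument.

\begin{lemma}\label{linterp}
Let $(X,d,\meas)$ be $\CD(0,\infty)$, and let $\nu_0\leq a\meas$ and $\nu_1\leq b\meas$ be measures with bounded support and the same positive mass. Then there is an optimal geodesic plan $\Pi$ from $\nu_0$ to $\nu_1$ with
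\[
(e_t)_\#\Pi\leq a^{1-t}b^t\meas\qquad\forall t\in[0,1].
\]
\end{lemma}
\begin{proof}
We may assume that $\nu_0$ and $\nu_1$ are probability measures. Let $\mathcal I$ be the set of the measures $(e_{1/2})_\#\Pi$, with $\Pi$ optimal from $\nu_0$ to $\nu_1$. It is nonempty, convex and weakly compact. It suffices to find $\mu\in\mathcal I$ with $\mu\leq\Lambda\meas$, where $\Lambda=\sqrt{ab}$. Indeed, repeated bisection then defines a $W_2$-geodesic with the required bounds at dyadic times, and the bounds pass to the limit.

Write $\mu=\rho\meas+\mu^s$, with $\mu^s$ singular, and consider the excess
\[
E(\mu)=\int(\rho-\Lambda)^+d\meas+|\mu^s|=\sup\Bigl\{\int f\,d(\mu-\Lambda\meas):\ f\in C(X;[0,1])\Bigr\}.
\]
It is convex and weakly lower semicontinuous, so it has minimizers in $\mathcal I$. Let $\alpha$ be the supremum of $\meas(\{\rho>\Lambda\})$ over the minimizers, and let $\mu_i$ be a maximizing sequence. Then $\mu=\sum_{i\geq1}2^{-i}\mu_i$ is a minimizer, and $(\rho-\Lambda)^+=\sum_i2^{-i}(\rho_i-\Lambda)^+$ a.e. Hence $\meas(\{\rho>\Lambda\})=\alpha$.

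Suppose that $E(\mu)>0$. Let $A$ be the union of $\{\rho>\Lambda+\delta\}$ and of an $\meas$-null set carrying $\mu^s$. As $\delta\downarrow0$ we have $\mu(A)\to\Lambda\alpha+E(\mu)$, so we can fix $\delta>0$ with $\theta:=\mu(A)>\Lambda\alpha$. Write $\mu=(e_{1/2})_\#\Pi$ and let $\Pi'$ be the normalized restriction of $\Pi$ to $\{\gamma_{1/2}\in A\}$. Its endpoint marginals have densities bounded by $a/\theta$ and $b/\theta$. By $\CD(0,\infty)$ they are joined by an optimal plan $\Pi''$ whose midpoint $\zeta\meas$ has entropy at most $\log(\Lambda/\theta)$. Jensen's inequality gives
\[
\meas(\{\zeta>0\})\geq\theta/\Lambda>\alpha.
\]
Choose $\epsilon>0$ with $(1-\epsilon)(\Lambda+\delta)>\Lambda$. The plan $\Pi+\epsilon\theta(\Pi''-\Pi')$ is optimal, so $\mu_\epsilon=\mu-\epsilon\mu|_A+\epsilon\theta\zeta\meas$ belongs to $\mathcal I$. Subtracting $\epsilon\mu|_A$ lowers the excess by exactly $\epsilon\theta$, and adding $\epsilon\theta\zeta\meas$ raises it by at most $\epsilon\theta$. Thus $\mu_\epsilon$ is a minimizer and the increase is exactly $\epsilon\theta$. This forces the density of $\mu_\epsilon$ to exceed $\Lambda$ a.e.\ on $\{\zeta>0\}$, contradicting the definition of $\alpha$.
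\end{proof}

\section{The min-max spectra}

Let $\Sigma$ be the unit sphere of $L^p(\meas)$. The Krasnoselskii genus of a nonempty compact symmetric set $V\subset\Sigma$ is the least $n$ for which there is an odd continuous map $V\to\R^n\setminus\{0\}$. For $k\geq1$ we consider the number
\[
\inf_V\sup_{u\in V}\Ch_p(u),
\]
with $\inf\emptyset=+\infty$, for three classes of sets $V$. We denote it by
\begin{itemize}
\item $\lambda_k^\gen$, when $V$ ranges over the compact symmetric subsets of $\Sigma$ of genus at least $k$;
\item $\lambda_k^\sph$, when $V$ ranges over the images of odd continuous maps $\mathbb S^{k-1}\to\Sigma$;
\item $\lambda_k^\lin$, when $V$ ranges over the unit spheres of $k$-dimensional subspaces.
\end{itemize}
Each sequence is nondecreasing and vanishes for $k=1$. For $p=2$, the first one is the Krasnoselskii spectrum of \cite{AHP}. The second was introduced in \cite{DR}, where it is shown to consist of eigenvalues for the Euclidean $p$-Laplacian. Its terms are also called cogenus eigenvalues, see \cite{Bobkov}. We shall not use the eigenvalue equation, and we do not assume that the spectrum is discrete.

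\begin{proposition}\label{pspectra}
The following properties hold.
\begin{itemize}
\item[(1)] $\lambda_k^\gen\leq\lambda_k^\sph\leq\lambda_k^\lin$ for all $k$.
\item[(2)] If $\lambda>\lambda_2^\gen$, there is $z\in\Sigma$ with $\int z\,d\meas=0$ and $\Ch_p(z)\leq\lambda$.
\item[(3)] $\lambda_2^\lin\leq2^p\lambda_2^\gen$.
\item[(4)] If $p=2$ and $\Ch_2$ is quadratic, the three sequences coincide with the min-max values of the associated self-adjoint operator.
\end{itemize}
\end{proposition}
\begin{proof}
By the Borsuk--Ulam theorem, an odd continuous image of $\mathbb S^{k-1}$ has genus at least $k$. This proves (1). Any $k-1$ continuous linear functionals have a common zero on a set of genus at least $k$. For $k=2$ this gives (2), and together with Courant's max-min principle it gives (4). Finally, let $z$ be as in (2) and $u=a+bz$. Then $|a|=|\int u\,d\meas|\leq\|u\|$, so $|b|\leq2\|u\|$ and $\Ch_p(u)\leq2^p\lambda\|u\|^p$. This proves (3).
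\end{proof}

\section{Setup and main results}

From now on $(X,d,\meas)$ is a proper $\CD(0,\infty)$ space with $\meas(X)=1$.

\begin{theorem}[Growth of eigenvalues]\label{tmain}
There is a constant $C$, depending only on $p$, such that
\[
\lambda_k^\sph\leq C\Bigl(\frac kl\Bigr)^p\lambda_l^\sph\qquad\text{and}\qquad
\lambda_k^\lin\leq C\Bigl(\frac kl\Bigr)^p\lambda_l^\lin\qquad\forall k\geq l\geq2.
\]
\end{theorem}

We deduce it from a statement about the cones
\[
\mathcal C_\lambda=\bigl\{u\in L^p(\meas):\ \Ch_p(u)\leq\lambda\|u\|^p\bigr\}.
\]

\begin{theorem}[Disjoint copies of a sublevel set]\label{tcopies}
Let $\lambda>\lambda_2^\gen$ and let $j\geq1$ be an integer. There are disjoint Borel sets $X_1,\dots,X_j$ and bounded linear operators $T_1,\dots,T_j$ on $L^p(\meas)$ such that $T_iu$ vanishes outside $X_i$ for every $u$, and
\begin{equation}\label{eq:copies}
\|T_iu\|^p\geq\frac cj\|u\|^p,\qquad\Ch_p(T_iu)\leq Cj^{p-1}\lambda\|u\|^p\qquad\forall u\in\mathcal C_\lambda.
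\end{equation}
The constants $c$ and $C$ depend only on $p$.
\end{theorem}

Theorem~\ref{tcopies} is proved in Section~\ref{sec:copies}.

\smallskip\noindent
{\bf Proof of Theorem~\ref{tmain}.} Let $j=\lceil k/l\rceil\leq2k/l$ and $\lambda>\lambda_2^\gen$. If $u_1,\dots,u_j\in\mathcal C_\lambda$ and $u=\sum_iT_iu_i$, locality and \eqref{eq:copies} give
\[
\|u\|^p\geq\frac cj\sum_i\|u_i\|^p,\qquad
\Ch_p(u)=\sum_i\Ch_p(T_iu_i)\leq Cj^{p-1}\lambda\sum_i\|u_i\|^p.
\]
Hence $u\in\mathcal C_{Cj^p\lambda}$, and $u\neq0$ unless all the $u_i$ vanish.

If $\lambda>\lambda_l^\lin$, the cone $\mathcal C_\lambda$ contains a subspace $L$ of dimension $l$. Then $\sum_iT_iL$ has dimension $jl\geq k$, and so $\lambda_k^\lin\leq Cj^p\lambda$.

If $\lambda>\lambda_l^\sph$, take an odd continuous map $f:\mathbb S^{l-1}\to\Sigma\cap\mathcal C_\lambda$ and extend it $1$-homogeneously to $\R^l$. The map $(a_1,\dots,a_j)\mapsto\sum_iT_if(a_i)$ is odd, continuous and nowhere zero on $\mathbb S^{jl-1}$. Normalizing it, we get $\lambda_k^\sph\leq Cj^p\lambda$. \qed

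\smallskip
Proposition~\ref{pspectra} gives at once the following two corollaries.

\begin{corollary}\label{clinear}
There is an absolute constant $C$ such that the min-max values $0=\lambda_1\leq\lambda_2\leq\dots$ of the Laplacian of any proper $\RCD(0,\infty)$ probability space satisfy
\[
\lambda_k\leq C\Bigl(\frac kl\Bigr)^2\lambda_l\qquad\text{and}\qquad\lambda_{l+1}\leq C\lambda_l\qquad\forall k\geq l\geq2.
\]
This applies, in every dimension, to closed connected weighted Riemannian manifolds with nonnegative Bakry--\'Emery Ricci curvature, to the Neumann problem on bounded convex domains, and to log-concave probability measures on Euclidean space.
\end{corollary}

\begin{corollary}\label{cgenus}
In every proper $\CD(0,\infty)$ probability space, the Krasnoselskii spectrum of $\Ch_p$ satisfies $\lambda_k^\gen\leq Ck^p\lambda_2^\gen$ for all $k\geq2$, with $C$ depending only on $p$.
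\end{corollary}

The exponent is optimal, since on an interval all three sequences grow like $k^p$. The curvature hypothesis cannot be relaxed to $\CD(K,\infty)$ with $K<0$. Indeed, on hyperbolic surfaces of genus $2$ one can make $\lambda_2$ arbitrarily small by pinching a separating geodesic, whereas $\lambda_3>1/4$ by \cite{OR}.

\section{From long to short transports}

The aim of this section is the following result.

\begin{proposition}\label{pshort}
Let $s>0$ and let $S,B\subset X$ be bounded Borel sets with
\[
d(S,B)\geq50s,\qquad\meas(B)\geq\tfrac12\meas(S)>0.
\]
Then there is a geodesic plan $\Pi$, concentrated on a Borel set $G$ of geodesics, such that:
\begin{itemize}
\item[(1)] $|\Pi|\geq\meas(S)/2000$ and $(e_t)_\#\Pi\leq2\meas$ for all $t\in[0,1]$;
\item[(2)] every $\gamma\in G$ starts in $S$ and has length at most $6s$;
\item[(3)] $d(\gamma'_0,\gamma_1)\geq s/2$ for all $\gamma,\gamma'\in G$.
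\end{itemize}
\end{proposition}

An optimal plan from $S$ to $B$ may use geodesics of very different lengths. Their initial segments of length $s$ are then traversed at different times, and Lemma~\ref{linterp} does not control how much these segments overlap. We therefore split $S$ into well separated pieces, each of which can be transported at a single scale. The price is a large density on the target, which is harmless near $t=0$ thanks to the geometric mean in Lemma~\ref{linterp}.

We start with a measurable version of the fact that the endpoints of a maximal matching cover all the edges of a graph. Given bounded Borel sets $S,B$ and numbers $R,a>0$, an \emph{$(R,a)$-matching} is a measure on $X\times X$ concentrated on $\{d\leq R\}$, whose marginals are bounded by $\meas|_S$ and $a\meas|_B$ respectively. These measures form a weakly compact set. We denote by $M(R,a)$ their largest mass.

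\begin{lemma}\label{lmatching}
There are Borel sets $S^*\subset S$ and $B^*\subset B$ such that
\[
\meas(S^*)\leq M(R,a),\qquad\meas(B^*)\leq\frac{M(R,a)}a,\qquad d(S\setminus S^*,B\setminus B^*)\geq R.
\]
\end{lemma}
\begin{proof}
Let $f_0\meas$ and $f_1\meas$ be the marginals of a matching of largest mass, and consider the residual measures $\sigma_0=(1-f_0)\meas|_S$ and $\sigma_1=(a-f_1)\meas|_B$. Their supports are at distance at least $R$. Otherwise we could enlarge the matching by a small multiple of $(\sigma_0\otimes\sigma_1)|_{\{d<R\}}$. Set $S^*=S\setminus{\rm supp\,}\sigma_0$ and $B^*=B\setminus{\rm supp\,}\sigma_1$. Then $f_0=1$ a.e.\ on $S^*$ and $f_1=a$ a.e.\ on $B^*$, which gives the bounds on the measures.
\end{proof}

The next lemma treats a single scale. We put $r_n=50\cdot2^n$ for $n\geq0$.

\begin{lemma}\label{lsingle}
Let $N,B$ be bounded Borel sets with $d(N,B)\geq r_n$, and let $\pi\neq0$ be a $(3r_n,4^{n+2})$-matching from $N$ to $B$. Then there is a geodesic plan $\Pi$, concentrated on a Borel set $G$, with $|\Pi|\geq|\pi|/250$ and $(e_t)_\#\Pi\leq2\meas$ for all $t$. The geodesics of $G$ start in $N$, have length at most $6$, and satisfy $d(\gamma_0',\gamma_1)\geq1/2$ for all $\gamma,\gamma'\in G$.
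\end{lemma}
\begin{proof}
Write $r=r_n$. Lemma~\ref{linterp} gives an optimal plan $\hat\Pi$ between the marginals of $\pi$ with
\begin{equation}\label{eq:early}
(e_t)_\#\hat\Pi\leq4^{(n+2)t}\meas\leq2\meas\qquad\text{for }0\leq t\leq1/r.
\end{equation}
Almost every geodesic starts in $N$ and has length at least $r$. By optimality, $\int d^2(\gamma_0,\gamma_1)\,d\hat\Pi\leq9r^2|\pi|$. Let $\varphi$ be a Kantorovich potential, and let $\hat G$ be the set of geodesics which start in $N$, satisfy \eqref{eq:potential} and have length in $[r,6r]$. By Chebyshev's inequality, $\hat\Pi(\hat G)\geq\frac34|\pi|$.

Suppose that $\gamma,\gamma'\in\hat G$ have lengths $L,L'$ and that $d(\gamma_0',\gamma_{1/r})<1/2$. Since $1\leq L/r\leq6$, we have $d(\gamma_0',\gamma_1)\leq L-1/2$ and $d(\gamma_0,\gamma_0')\leq7$. Applying \eqref{eq:potential} to $\gamma$ and then to $\gamma'$, we find
\[
\frac r2\leq L^2-\Bigl(L-\frac12\Bigr)^2\leq\varphi(\gamma_0)-\varphi(\gamma_0')\leq(L'+7)^2-(L')^2\leq85r.
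\]
Hence the integers $\lfloor2\varphi(\gamma_0)/r\rfloor$ and $\lfloor2\varphi(\gamma_0')/r\rfloor$ are distinct modulo $172$.

Split $\hat G$ into $172$ classes according to the residue of $\lfloor2\varphi(\gamma_0)/r\rfloor$. One class has mass greater than $|\pi|/250$, and so does a compact subset of it. Restrict $\hat\Pi$ to this subset and replace each $\gamma$ by $t\mapsto\gamma_{t/r}$. By \eqref{eq:early} and the previous paragraph, the resulting plan has the required properties.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{pshort}.} By scaling we may assume that $s=1$. Put $\sigma=\meas(S)$ and $\delta_n=2^{-n-3}\sigma$. We shrink $S$ and $B$ in stages $n=0,1,\dots$, keeping the same names for the current sets, and we always compute $M(R,a)$ for the current sets. At the beginning of stage $n$ we shall have $d(S,B)\geq r_n$. This is true for $n=0$.

\smallskip\noindent
\emph{Extraction of a piece.} Suppose that during stage $n$ we have $M(2r_n,1)\geq\delta_n$. Set
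\[
R_i=2r_n+13i,\qquad M_i=M(R_i,4^i).
\]
Since $M_0\geq2^{-n-3}\sigma$ and $M_i\leq\sigma$ for all $i$, there is $0\leq i\leq n+2$ with $M_{i+1}\leq2M_i$. Notice that $R_i\leq3r_n$. Lemma~\ref{lmatching}, with parameters $(R_{i+1},4^{i+1})$, gives sets $S^*,B^*$ with
\[
\meas(S^*)\leq2M_i,\qquad4^i\meas(B^*)\leq\tfrac12M_i,\qquad d(S\setminus S^*,B\setminus B^*)\geq R_i+13.
\]
Take an $(R_i,4^i)$-matching of mass $M_i$, and let $\pi$ be its restriction to $X\times(B\setminus B^*)$. Then
\[
|\pi|\geq\tfrac12M_i\geq\tfrac14\meas(S^*),
\]
and the first marginal of $\pi$ is concentrated on
\[
N=\{x\in S:\ d(x,B\setminus B^*)\leq R_i\}.
\]
By the triangle inequality,
\begin{equation}\label{eq:separated}
N\subset S^*,\qquad d(N,S\setminus S^*)\geq13.
\end{equation}
Lemma~\ref{lsingle} provides a geodesic plan starting from $N$, of mass at least $\meas(S^*)/1000$. We record this plan, replace $S$ by $S\setminus S^*$, and leave $B$ unchanged.

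\smallskip\noindent
\emph{End of a stage.} Each extraction lowers $\meas(S)$ by at least $|\pi|\geq\delta_n/2$. So after finitely many extractions, possibly none, we have $M(2r_n,1)<\delta_n$. By Lemma~\ref{lmatching} we can then discard a set of measure less than $\delta_n$ from each of $S$ and $B$, so as to obtain $d(S,B)\geq2r_n=r_{n+1}$. This ends stage $n$.

\smallskip\noindent
\emph{Conclusion.} Since $\sum_n\delta_n=\sigma/4$, the set $B$ never becomes empty. The original sets are bounded, so $S$ is empty after finitely many stages. At most $\sigma/4$ of its measure has been discarded, and therefore the extracted sets $S^*$ have total measure at least $3\sigma/4$.

Let $\Pi$ be the sum of the recorded plans and let $G$ be the union of the corresponding sets of geodesics. Then $|\Pi|\geq\sigma/2000$, and (2) holds. By \eqref{eq:separated}, the sets $N$ of two different extractions are at distance at least $13$. The geodesics have length at most $6$, so those belonging to different extractions stay at distance at least $1$ from each other. Thus the density bound in (1) and property (3) pass from the single plans to their sum. \qed

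\smallskip
We shall use the proposition in the following form.

\begin{corollary}\label{cshort}
Let $s>0$ and let $w\in W^{1,p}$ satisfy $0\leq w\leq1$ and $\meas(\{w>0\})\leq1/2$. Put $a=\meas(\{w=1\})$ and assume that
\[
a>400\,s\int|Dw|\,d\meas.
\]
Then there are a geodesic plan $\Pi$ and a $(2/s)$-Lipschitz function $q:X\to[0,1]$ with the following properties: $|\Pi|\geq a/4000$, $(e_t)_\#\Pi\leq2\meas$ for all $t$, and $\Pi$-a.e.\ $\gamma$ has length at most $6s$ and satisfies
\[
w(\gamma_0)=1,\qquad q(\gamma_0)=1,\qquad q(\gamma_1)=0.
\]
\end{corollary}
\begin{proof}
Since $\meas(\{w=0\})\geq a$, we can choose bounded Borel sets $S_0\subset\{w=1\}$ and $B_0\subset\{w=0\}$ of measure at least $9a/10$. Let $M=M(50s,1)$ for these two sets. If $M>0$, apply Lemma~\ref{linterp} to the marginals of a matching of mass $M$. We obtain a plan of mass $M$ all of whose marginals are bounded by $\meas$. By optimality and Chebyshev's inequality, three quarters of its mass is carried by geodesics of length at most $100s$. Hence \eqref{eq:testplan} gives
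\[
\tfrac34M\leq100\,s\int|Dw|\,d\meas<\tfrac14a.
\]
So $M<a/3$ in every case. By Lemma~\ref{lmatching} there are $S\subset S_0$ and $B\subset B_0$, of measure at least $a/2$, with $d(S,B)\geq50s$. As $\meas(S)\leq a$, Proposition~\ref{pshort} applies. It remains to set $q(x)=(1-2d(x,e_0(G))/s)^+$.
\end{proof}

\section{Existence of an oscillating function}

Let $\A$ be the set of functions in $W^{1,p}$ with values in $[0,1]$. The function $g$ in the next theorem is our substitute for a coordinate. Property (a) says that its energy does not concentrate on a small set of values. Property (b) says that it oscillates at scale $s$, in a way that is seen by every function of mean zero and low energy.

\begin{theorem}\label{tphase}
There are constants $c_1,C_1>0$, depending only on $p$, such that for every $s>0$ there exists $g\in\A$ with the following properties.
\begin{itemize}
\item[(a)] For all $u\in W^{1,p}$ and all continuous $\omega:[0,1]\to[0,\infty)$,
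\[
\int|u|^p\omega(g)|Dg|^pd\meas\leq C_1\bigl(s^{-p}\|u\|^p+\Ch_p(u)\bigr)\int_0^1\omega(\tau)\,d\tau.
\]
\item[(b)] For all $u\in W^{1,p}$ with $\int u\,d\meas=0$ and all $h\in\A$,
\[
\int|u|^p\bigl(|g-h|+s|Dh|\bigr)d\meas\geq c_1\|u\|^p-C_1s^p\Ch_p(u).
\]
\end{itemize}
\end{theorem}

\subsection{The variational problem}

Fix $s>0$ and set
\[
c_0=10^{-5},\qquad\kappa=\tfrac14\,3^{-p}c_0.
\]
For a Borel function $f:X\to[0,1]$ define
\[
\Osc(f)=\inf_{h\in\A}\int\bigl(|f-h|+s|Dh|\bigr)d\meas,\qquad\Phi(f)=\Osc(f)-\kappa s^p\Ch_p(f).
\]
Thus $\Osc$ is a $K$-functional in the sense of interpolation theory. It takes values in $[0,1]$ and is $1$-Lipschitz for the $L^1(\meas)$ distance.

With this distance, the classes of $[0,1]$-valued functions form a complete metric space, in which $L^1$ and $L^p$ convergence coincide. Therefore $\Phi$ is upper semicontinuous and bounded above. By Ekeland's variational principle \cite{Ekeland} there is $g\in\A$ such that
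\begin{equation}\label{eq:ekeland}
\Phi(g')\leq\Phi(g)+\kappa\int|g'-g|\,d\meas\qquad\forall g'\in\A.
\end{equation}
We show that this function has the properties stated in Theorem~\ref{tphase}.

\subsection{The upper bound}

This part does not use the curvature condition.

\smallskip\noindent
{\bf Proof of (a) in Theorem~\ref{tphase}.} Since $\Osc$ is $1$-Lipschitz and $\kappa\leq1$, \eqref{eq:ekeland} implies
\begin{equation}\label{eq:almostmin}
\Ch_p(g)\leq\Ch_p(g')+\frac2{\kappa s^p}\int|g'-g|\,d\meas\qquad\forall g'\in\A.
\end{equation}
By truncation and monotone convergence we may assume that $u$ is bounded. We may also assume that $\int_0^1\omega=1$. Put $f=|u|^p$ and $\Theta(\tau)=\int_0^\tau\omega$, so that $0\leq\Theta\leq1$ on $[0,1]$. For small $t>0$ the function $g_t=g-tf\Theta(g)$ belongs to $\A$, and the chain rule gives
\[
|Dg_t|\leq\bigl(1-tf\omega(g)\bigr)|Dg|+t|Df|.
\]
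We insert $g_t$ in \eqref{eq:almostmin}, divide by $pt$ and let $t\downarrow0$, to get
\[
\int f\omega(g)|Dg|^pd\meas\leq\int|Dg|^{p-1}|Df|\,d\meas+Cs^{-p}\int f\,d\meas.
\]
Since $|Df|\leq p|u|^{p-1}|Du|$, Young's inequality yields
\begin{equation}\label{eq:caccioppoli}
\int|u|^p\omega(g)|Dg|^pd\meas\leq\frac12\int|u|^p|Dg|^pd\meas+C\bigl(\Ch_p(u)+s^{-p}\|u\|^p\bigr).
\end{equation}
The integral on the right is finite because $u$ is bounded. The choice $\omega\equiv1$ shows that it is at most $C(\Ch_p(u)+s^{-p}\|u\|^p)$. Substituting this in \eqref{eq:caccioppoli} proves (a). \qed

\subsection{The lower bound}

Fix $h\in\A$ and write
\[
E=|g-h|+s|Dh|.
\]
We first show that $E$ cannot be small on a region with small boundary.

\begin{lemma}\label{llocal}
Let $w,\tilde w\in\A$ satisfy $\meas(\{w>0\})\leq1/2$ and $\tilde w=1$ on $\{w>0\}$. Then
\begin{equation}\label{eq:local}
\begin{split}
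c_0\,\meas(\{w=1\})\leq{}&\int\tilde wE\,d\meas+s\int\bigl(|Dw|+|D\tilde w|\bigr)d\meas\\
&+2^{p+1}\kappa\,\meas(\{w>0\})+\kappa s^p\Ch_p(w).
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
Let $a=\meas(\{w=1\})$. If $a\leq400s\int|Dw|\,d\meas$ there is nothing to prove. Otherwise let $\Pi$ and $q$ be given by Corollary~\ref{cshort}, and consider the competitor
\[
g'=\max\bigl\{\min\{g,1-w\},\ \min\{q,w\}\bigr\}\in\A.
\]
It agrees with $g$ on $\{w=0\}$, and at every point it agrees with one of $g$, $1-w$, $q$ and $w$. By locality,
\[
\Ch_p(g')\leq\Ch_p(g)+\Ch_p(w)+(2/s)^p\meas(\{w>0\}).
\]
Hence \eqref{eq:ekeland} gives
\begin{equation}\label{eq:oscupper}
\Osc(g')\leq\Osc(g)+2^{p+1}\kappa\,\meas(\{w>0\})+\kappa s^p\Ch_p(w).
\end{equation}

To bound $\Osc(g')$ from below, take any $h'\in\A$ and put $E'=|g'-h'|+s|Dh'|$. The function $h''=(1-\tilde w)h'+\tilde wh$ belongs to $\A$ and satisfies
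\[
|Dh''|\leq(1-\tilde w)|Dh'|+\tilde w|Dh|+|D\tilde w|.
\]
We use it in the definition of $\Osc(g)$. Since $g=g'$ on $\{\tilde w<1\}$ and $w\leq\tilde w$, we obtain
\begin{equation}\label{eq:gluing}
\Osc(g)\leq\int E'd\meas-\int wE'd\meas+\int\tilde wE\,d\meas+s\int|D\tilde w|\,d\meas.
\end{equation}

For $\Pi$-a.e.\ $\gamma$ we have $w(\gamma_0)=g'(\gamma_0)=1$ and $g'(\gamma_1)\leq1-w(\gamma_1)$. As $w(1-w)\leq1/4$, it follows that
\[
(wh')(\gamma_0)\geq1-(wE')(\gamma_0),\qquad(wh')(\gamma_1)\leq\tfrac14+(wE')(\gamma_1).
\]
We subtract these inequalities and integrate with respect to $\Pi$. Using the bound on the marginals and \eqref{eq:testplan}, we find
\[
\tfrac34|\Pi|\leq4\int wE'd\meas+12s\int|D(wh')|\,d\meas\leq16\int wE'd\meas+12s\int|Dw|\,d\meas.
\]
Since $|\Pi|\geq a/4000$, this gives $\int wE'd\meas\geq c_0a-s\int|Dw|\,d\meas$. Inserting this in \eqref{eq:gluing} and taking the infimum over $h'$, we get
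\[
\Osc(g')\geq\Osc(g)+c_0a-\int\tilde wE\,d\meas-s\int\bigl(|Dw|+|D\tilde w|\bigr)d\meas.
\]
Comparison with \eqref{eq:oscupper} proves the lemma.
\end{proof}

\noindent{\bf Proof of (b) in Theorem~\ref{tphase}.} Consider first a nonnegative $v\in W^{1,p}$ with $\meas(\{v>0\})\leq1/2$. For $t>0$ we apply Lemma~\ref{llocal} to
\[
w=\min\{1,(v/t-2)^+\},\qquad\tilde w=\min\{1,(v/t-1)^+\}.
\]
Here $\{w=1\}=\{v\geq3t\}$, $\{w>0\}=\{v>2t\}$ and $\tilde w\leq1_{\{v>t\}}$, while
\[
|Dw|\leq t^{-1}|Dv|\,1_{\{2t<v<3t\}},\qquad|D\tilde w|\leq t^{-1}|Dv|\,1_{\{t<v<2t\}}.
\]
We insert these bounds in \eqref{eq:local}, multiply by $pt^{p-1}$ and integrate over $t\in(0,\infty)$. Since $3^{-p}c_0=4\kappa$, Fubini's theorem gives
\[
4\kappa\|v\|^p\leq\int v^pE\,d\meas+\frac{ps}{p-1}\int v^{p-1}|Dv|\,d\meas+2\kappa\|v\|^p+p\kappa s^p\Ch_p(v).
\]
By Young's inequality,
\begin{equation}\label{eq:smallsupport}
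\kappa\|v\|^p\leq\int v^pE\,d\meas+Cs^p\Ch_p(v).
\end{equation}

Now let $u\in W^{1,p}$ have mean zero. Changing its sign if necessary, we may assume that $\meas(\{u<0\})\leq1/2$. Put $\theta=2\int u^+d\meas=2\int u^-d\meas\leq2\|u^-\|$. Then $\meas(\{u>\theta\})\leq1/2$ by Markov's inequality, and
\[
\|u\|\leq\|u^-\|+\theta+\|(u-\theta)^+\|\leq3\|u^-\|+\|(u-\theta)^+\|.
\]
So one of the functions $u^-$ and $(u-\theta)^+$ has norm at least $\|u\|/4$. Call it $v$. Since $v\leq|u|$ and $\Ch_p(v)\leq\Ch_p(u)$, inequality \eqref{eq:smallsupport} yields (b) with $c_1=4^{-p}\kappa$. \qed

\section{Disjoint copies of the sublevel sets}\label{sec:copies}

We now cut the range of $g$ into thin periodic layers. The point of the next lemma is that \emph{every} layer carries its share of \emph{every} function of mean zero and low energy.

\begin{lemma}\label{llayers}
Let $\lambda>0$ and let $J\geq1$ be an integer. There are Borel functions $\eta_0,\dots,\eta_{J-1}:X\to[0,1]$, positive on pairwise disjoint sets, with the following properties. If $\|y\|\leq2$ and $\Ch_p(y)\leq\lambda$, then
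\begin{equation}\label{eq:layerenergy}
\Ch_p(\eta_iy)\leq CJ^{p-1}\lambda\qquad\forall i.
\end{equation}
If in addition $\int y\,d\meas=0$ and $\|y\|\geq1/2$, then
\begin{equation}\label{eq:layermass}
\|\eta_iy\|^p\geq c/J\qquad\forall i.
\end{equation}
\end{lemma}
\begin{proof}
Fix an integer $Q\geq4/c_1$ and a number $\epsilon\in(0,1]$ with $C_1\epsilon\leq2^{-p}c_1/4$, both depending only on $p$. Let $g$ be given by Theorem~\ref{tphase} with $s^p=\epsilon/\lambda$. For $y$ as in the statement, property (a) becomes
\begin{equation}\label{eq:aused}
\int|y|^p\omega(g)|Dg|^pd\meas\leq Cs^{-p}\int_0^1\omega(\tau)\,d\tau.
\end{equation}
Fix $\beta\in C^1(\R;[0,1])$ with support in $(0,1)$ and $\beta=1$ on $[1/3,2/3]$, and let $b=\int\beta^p\in[1/3,1]$. For $0\leq i\leq J-1$ set
\[
\chi_i(\tau)=\sum_{n\in\mathbb Z}\beta\bigl(J(Q\tau-n)-i\bigr),\qquad\eta_i=\chi_i(g).
\]
The functions $\chi_i$ have period $1/Q$ and disjoint supports, and
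\[
\int_0^1\chi_i^p\,d\tau=\frac bJ,\qquad\int_0^1|\chi_i'|^pd\tau\leq CJ^{p-1}.
\]
If $y$ is bounded, the chain rule and \eqref{eq:aused} with $\omega=|\chi_i'|^p$ give
\[
\Ch_p(\eta_iy)\leq2^p\Ch_p(y)+2^p\int|y|^p|\chi_i'(g)|^p|Dg|^pd\meas\leq CJ^{p-1}\lambda.
\]
The general case of \eqref{eq:layerenergy} follows by truncation and lower semicontinuity.

To prove \eqref{eq:layermass}, consider the staircase function
\[
\Theta_i(\tau)=\frac Jb\int_0^\tau\chi_i^p.
\]
It is nondecreasing and fixes the multiples of $1/Q$. Therefore $h=\Theta_i(g)$ belongs to $\A$, with
\[
|g-h|\leq\frac1Q\leq\frac{c_1}4,\qquad|Dh|\leq3J\eta_i^p|Dg|.
\]
Moreover $C_1s^p\Ch_p(y)\leq C_1\epsilon\leq\frac14c_1\|y\|^p$. Property (b) then gives
\[
3Js\int|y|^p\eta_i^p|Dg|\,d\meas\geq\frac{c_1}2\|y\|^p\geq2^{-p-1}c_1.
\]
On the other hand, by H\"older's inequality and \eqref{eq:aused} with $\omega=\chi_i^p$,
\[
\int|y|^p\eta_i^p|Dg|\,d\meas\leq\|\eta_iy\|^{p-1}\Bigl(\int|y|^p\eta_i^p|Dg|^pd\meas\Bigr)^{1/p}\leq\frac C{sJ^{1/p}}\|\eta_iy\|^{p-1}.
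\]
Together these give $\|\eta_iy\|^{p-1}\geq cJ^{-(p-1)/p}$, which is \eqref{eq:layermass}.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{tcopies}.} By Proposition~\ref{pspectra} there is $z$ with $\|z\|=1$, $\int z\,d\meas=0$ and $\Ch_p(z)\leq\lambda$. Apply Lemma~\ref{llayers} with $J=2j$. Writing $\bar u=\int u\,d\meas$, define for $1\leq i\leq j$
\[
T_iu=\eta_{2i-2}\,(u-\bar u)+\bar u\,\eta_{2i-1}\,z,\qquad X_i=\{\eta_{2i-2}+\eta_{2i-1}>0\}.
\]
The operators $T_i$ are linear and bounded, the sets $X_i$ are disjoint, and $T_iu$ vanishes outside $X_i$.

By homogeneity, it suffices to check \eqref{eq:copies} when $\|u\|=1$ and $\Ch_p(u)\leq\lambda$. Then $|\bar u|\leq1$ and $\|u-\bar u\|\leq2$. Applying \eqref{eq:layerenergy} to $u-\bar u$ and to $z$, we obtain $\Ch_p(T_iu)\leq CJ^{p-1}\lambda$. The two terms of $T_iu$ live on disjoint sets, so
\[
\|T_iu\|^p=\|\eta_{2i-2}(u-\bar u)\|^p+|\bar u|^p\|\eta_{2i-1}z\|^p.
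\]
At least one of the numbers $\|u-\bar u\|$ and $|\bar u|$ is no smaller than $1/2$. By \eqref{eq:layermass}, the corresponding term is at least $c/j$. \qed

\begin{thebibliography}{99}

\bibitem{AGS13} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Density of Lipschitz functions and equivalence of weak gradients in metric measure spaces}, Rev. Mat. Iberoam. \textbf{29} (2013).

\bibitem{AGS14} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. \textbf{163} (2014).

\bibitem{AHP} L. Ambrosio, S. Honda, J. W. Portegies, \emph{Continuity of nonlinear eigenvalues in $\CD(K,\infty)$ spaces with respect to measured Gromov-Hausdorff convergence}, arXiv:1706.08368.

\bibitem{Bobkov} V. Bobkov, \emph{On Pleijel-type nodal domain bounds for the $p$-Laplacian}, arXiv:2606.31305.

\bibitem{Borell} C. Borell, \emph{Convex measures on locally convex spaces}, Ark. Mat. \textbf{12} (1974).

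\bibitem{Buser} P. Buser, \emph{A note on the isoperimetric constant}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982).

\bibitem{Cheng} S.-Y. Cheng, \emph{Eigenvalue comparison theorems and its geometric applications}, Math. Z. \textbf{143} (1975).

\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{Construction de laplaciens dont une partie finie du spectre est donn\'ee}, Ann. Sci. \'Ecole Norm. Sup. \textbf{20} (1987).

\bibitem{DR} P. Dr\'abek, S. B. Robinson, \emph{Resonance problems for the $p$-Laplacian}, J. Funct. Anal. \textbf{169} (1999).

\bibitem{Ekeland} I. Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. \textbf{47} (1974).

\bibitem{Funano} K. Funano, \emph{A universal inequality for Neumann eigenvalues of the Laplacian on a convex domain in Euclidean space}, Canad. Math. Bull. \textbf{67} (2024).

\bibitem{FS} K. Funano, T. Shioya, \emph{Concentration, Ricci curvature, and eigenvalues of Laplacian}, Geom. Funct. Anal. \textbf{23} (2013).

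\bibitem{KSYZ} A. Krist\'aly, Z. Shen, L. Yuan, W. Zhao, \emph{Nonlinear spectrums of Finsler manifolds}, arXiv:1907.01182.

\bibitem{KLLOT} T. C. Kwok, L. C. Lau, Y. T. Lee, S. Oveis Gharan, L. Trevisan, \emph{Improved Cheeger's inequality: analysis of spectral partitioning algorithms through higher order spectral gap}, Proceedings of STOC 2013.

\bibitem{Ledoux} M. Ledoux, \emph{Spectral gap, logarithmic Sobolev constant, and geometric bounds}, Surveys in Differential Geometry IX, International Press, 2004.

\bibitem{LR} T. Leighton, S. Rao, \emph{Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms}, J. ACM \textbf{46} (1999).

\bibitem{Liu} S. Liu, \emph{An optimal dimension-free upper bound for eigenvalue ratios}, arXiv:1405.2213.

\bibitem{LV} J. Lott, C. Villani, \emph{Ricci curvature for metric-measure spaces via optimal transport}, Ann. of Math. \textbf{169} (2009).

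\bibitem{Mazurowski} L. Mazurowski, \emph{A Weyl law for the $p$-Laplacian}, arXiv:1910.11855.

\bibitem{Milman} E. Milman, \emph{On the role of convexity in isoperimetry, spectral gap and concentration}, Invent. Math. \textbf{177} (2009).

\bibitem{NRV} F. Nobili, F. Renzi, F. Vitillaro, \emph{Mosco-convergence of Cheeger energies on varying spaces satisfying curvature dimension conditions}, arXiv:2511.13320.

\bibitem{OR} J.-P. Otal, E. Rosas, \emph{Pour toute surface hyperbolique de genre $g$, $\lambda_{2g-2}>1/4$}, Duke Math. J. \textbf{150} (2009).

\bibitem{PPW} L. E. Payne, G. P\'olya, H. F. Weinberger, \emph{On the ratio of consecutive eigenvalues}, J. Math. and Phys. \textbf{35} (1956).

\bibitem{Rajala} T. Rajala, \emph{Interpolated measures with bounded density in metric spaces satisfying the curvature-dimension conditions of Sturm}, J. Funct. Anal. \textbf{263} (2012).

\bibitem{Shimoyama} S. Shimoyama, \emph{Mirror flows and $p$-Laplacian eigenvalue problems on metric measure spaces}, arXiv:2606.16376.

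\bibitem{Sturm} K.-T. Sturm, \emph{On the geometry of metric measure spaces. I}, Acta Math. \textbf{196} (2006).

\bibitem{Villani} C. Villani, \emph{Optimal transport. Old and new}, Springer, 2009.

\end{thebibliography}

\end{document}
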